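\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Acyclic Borel graphs of degree four are measurably $3$-colourable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an acyclic Borel graph with all degrees at most $4$. We prove that $G$ has a measurable proper $3$-colouring with respect to any Borel probability measure. This applies to every free action of the free group of rank two, and it implies that every $6$-regular treeing is measurably $5$-colourable.

For an arbitrary degree bound $d$, we prove that one colour more than the approximate chromatic number of the Bernoulli graphing is always enough.

On the regular tree, our colourings are finitary factors of i.i.d. with a doubly exponential tail for the coding radius. These results answer questions of Thornton.
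\end{abstract}

\section{Introduction}

Let $G$ be a Borel graph on a standard Borel space $X$ and let $\mu$ be a Borel probability measure on $X$. The \emph{measurable chromatic number} $\chi_{\mu}(G)$ is the least $k$ for which there is a $\mu$-measurable map $X\rightarrow\{1,\ldots,k\}$ that is \emph{proper}, meaning that adjacent points get different colours. An acyclic Borel graph that preserves $\mu$ is called a \emph{treeing}. The basic examples come from free probability measure preserving actions of free groups. Invariance of $\mu$ is not assumed in our theorems.

Suppose that $G$ is acyclic and has degrees at most $d$, where $d\geq3$. A. Kechris, S. Solecki and S. Todorcevic \cite{kst} showed that $d+1$ colours suffice for a Borel colouring, and A. Marks \cite{marks} showed that they may all be needed. The measurable Brooks theorem of C. Conley, A. Marks and R. Tucker-Drob \cite{cmt} gives $\chi_{\mu}(G)\leq d$. As $d$ tends to infinity, A. Bernshteyn \cite{bern1} obtained the bound $(1+o(1))d/\log d$, but his method does not reach small degrees. Our first theorem determines the optimal bound for $d=4$.

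\begin{theorem}
\label{four}Let $G$ be an acyclic Borel graph with degrees at most $4$. Then $\chi_{\mu}(G)\leq3$ for every Borel probability measure $\mu$. In particular, the Schreier graph of any free Borel action of the free group $F_{2}$, taken with respect to a free basis, is measurably $3$-colourable.
\end{theorem}

Two colours do not suffice for a Bernoulli action of $F_{2}$, since the words of even length act ergodically.

A Borel graph of bounded degree has a Borel maximal independent set \cite{kst}, and deleting this set lowers the maximal degree. So the Brooks bound is never sharp for acyclic graphs once $d\geq4$.

\begin{corollary}
\label{brooks}Let $d\geq4$ and let $G$ be an acyclic Borel graph with degrees at most $d$. Then $\chi_{\mu}(G)\leq d-1$ for every $\mu$.
\end{corollary}

The closest earlier work is due to R. Thornton \cite{thornton}. Using a greedy algorithm, he found a measurable $5$-colouring of one particular $6$-regular treeing, the Bernoulli graphing. He asked whether every $6$-regular treeing has one \cite[Problem 4.2]{thornton}, and recorded the question of whether $F_{2}$ has a measurable $3$-colouring \cite[Problem 4.1]{thornton}. Both answers are positive by the above.

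For general $d$ we compare all acyclic graphs to the Bernoulli graphing. Let $T=T_{d}$ be the $d$-regular tree, with vertex set $V$ and a fixed vertex $o$. A \emph{factor of i.i.d.} is a random labelling of $V$ obtained by applying a measurable $\mathrm{Aut}(T)$-equivariant map to independent uniform $[0,1]$-valued labels. Let $\chi_{d}^{\mathrm{ap}}$ be the least $k$ such that for every $\varepsilon>0$ there is a factor of i.i.d. with values in $\{1,\ldots,k\}$ in which an edge is monochromatic with probability less than $\varepsilon$. This is the \emph{approximate chromatic number} of the Bernoulli graphing of $T_{d}$.

\begin{theorem}
\label{plusone}Let $d\geq3$ and let $G$ be an acyclic Borel graph with degrees at most $d$. Then for every Borel probability measure $\mu$ we have
\[
\chi_{\mu}(G)\leq\chi_{d}^{\mathrm{ap}}+1\leq\left\lceil d/2\right\rceil +2\text{.}
\]
\end{theorem}

The Bernoulli graphing itself needs at least $\chi_{d}^{\mathrm{ap}}$ colours. Hence the largest measurable chromatic number of an acyclic graph of degree $d$ is either $\chi_{d}^{\mathrm{ap}}$ or $\chi_{d}^{\mathrm{ap}}+1$. We do not know whether the second value ever occurs.

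By H. Hatami, L. Lov\'{a}sz and B. Szegedy \cite{hls}, a factor of i.i.d. can be imitated on any $d$-regular treeing with arbitrarily small error. In general this error cannot be removed. For example, $T_{d}$ has a factor of i.i.d. perfect matching by R. Lyons and F. Nazarov \cite{ln}, while G. Kun \cite{kun} constructed $d$-regular treeings with no measurable perfect matching. Theorem \ref{plusone} says that for vertex colourings, removing the error costs at most one colour.

A factor of i.i.d. is \emph{finitary} if its value at $o$ is almost surely determined by the labels in some finite ball around $o$. The least radius of such a ball is the \emph{coding radius}. Our constructions are finitary in a strong sense.

\begin{theorem}
\label{finitary}Let $d=4$ and $k=3$, or let $d\geq3$ and $k=\chi_{d}^{\mathrm{ap}}+1$. Then $T_{d}$ has a finitary factor of i.i.d. proper $k$-colouring whose coding radius $\rho$ satisfies
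\[
P(\rho>r)\leq\exp(-e^{\beta r})
\]
for some $\beta>0$ and all large $r$.
\end{theorem}

In the terminology of distributed computing, these colouring problems have uniform complexity $O(\log\log(1/\varepsilon))$. Thornton \cite[Problem 4.3]{thornton} asked whether $o(\log(1/\varepsilon))$ is possible for $5$-colouring $T_{6}$. Since $\chi_{6}^{\mathrm{ap}}\leq4$, Theorem \ref{finitary} shows that it is.

All three theorems rest on one observation. Suppose that outside a sparse bad set, each vertex can change its colour by a bounded recolouring. Then a bad vertex can be inserted into the colouring whenever the nearby bad vertices inserted before it lie in at most two of its branches. The only obstacle to finding a good order of insertion is a deep subdivided binary tree of bad vertices. Such trees are so unlikely that the measurable Local Lemma can exclude them on any acyclic Borel graph. \bigskip

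Section \ref{sparse} contains the estimate on binary trees. In Section \ref{exact} we turn it into a criterion for the existence of exact colourings. We apply the criterion in Section \ref{extra} to obtain Theorem \ref{plusone}, and in Section \ref{greedy} to obtain Theorem \ref{four} and Theorem \ref{finitary}.

\section{Sparse factors of i.i.d. \label{sparse}}

We fix $d\geq3$ and write $N_{r}(v)$ for the ball of radius $r$ around $v$ in $T$, so $|N_{r}(v)|\leq d^{r+1}$. The components of $T-v$ are the \emph{branches at} $v$. We use the mass transport principle on $T$ freely; see \cite[Chapter 8]{lp}.

A \emph{local rule} of radius $R$ is an equivariant map whose input is a labelling of $V$ by a finite set, and whose output at $v$ depends only on the input on $N_{R}(v)$. Probabilities for local rules refer to independent uniform input labels. By martingale convergence, a finite valued factor of i.i.d. can be coupled with a local rule so that they differ at any given vertex with arbitrarily small probability.

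We need the edge-vertex entropy inequality, which goes back to L. Bowen \cite{bowen}; see \'{A}. Backhausz and B. Szegedy \cite[Section 4]{bsz}. It states that if $\xi$ is a finite valued factor of i.i.d. on $T_{d}$ and $o^{\prime}$ is a neighbour of $o$, then
\begin{equation}
H(\xi(o),\xi(o^{\prime}))\geq\left(2-\frac{2}{d}\right)H(\xi(o))\text{.}\tag{1}
\end{equation}
A known consequence is that sparse sets have average degree at most $2+o(1)$, see M. Rahman \cite{rahman}. We use it in the following form.

\begin{lemma}
\label{thin}Let $Y\subseteq V$ be a factor of i.i.d. with $\sigma=P(o\in Y)\in(0,1/2]$. Assume that every vertex of $Y$ has at least two neighbours in $Y$. Then
\[
P(o\in Y\text{ and }o\text{ has at least three neighbours in }Y)\leq\frac{5d\sigma}{\log(1/\sigma)}\text{.}
\]
\end{lemma}

\noindent\textbf{Proof.} Let $\xi$ be the indicator of $Y$, let $\sigma^{\prime}=P(o,o^{\prime}\in Y)$ and let $L=\log(1/\sigma)$. We have $H(\xi(o))\geq\sigma L$. Apply Gibbs' inequality with the distribution that gives mass $1-\sigma$ to $(0,0)$ and $\sigma/3$ to the other three pairs. This gives
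\[
H(\xi(o),\xi(o^{\prime}))\leq(2\sigma-\sigma^{\prime})\log\frac{3}{\sigma}+\log\frac{1}{1-\sigma}\leq(2\sigma-\sigma^{\prime})L+5\sigma\text{.}
\]
So (1) implies $d\sigma^{\prime}-2\sigma\leq5d\sigma/L$. The left hand side is the expectation of $\xi(o)(\deg_{Y}(o)-2)$, which is at least the probability in question. $\square$\bigskip

Let $M\geq1$ and $B\subseteq V$. The $M$\emph{-peeling} of $B$ is the sequence $B=B_{0}\supseteq B_{1}\supseteq\cdots$ given by
\[
B_{j+1}=\left\{v\in B_{j}\mid B_{j}\cap N_{M}(v)\text{ meets at least three branches at }v\right\}\text{.}
\]
It is essential in the next lemma that the hypothesis does not involve the radius of the rule.

\begin{lemma}
\label{peel}Let $D\geq0$ and $M=2D+3$. Let $B\subseteq V$ be given by a local rule, with
\[
P(o\in B)<e^{-40d^{2}(D+1)}\text{.}
\]
Then there exists $\beta>0$ such that the $M$-peeling of $B$ satisfies $P(o\in B_{j})\leq\exp(-e^{\beta j})$ for all large $j$.
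\end{lemma}

\noindent\textbf{Proof.} For distinct vertices $p,v$ we define recursively when $v$ is a $j$\emph{-fork away from} $p$. For $j=0$ this means that $v\in B$. The vertex $v$ is a $(j+1)$-fork away from $p$ if $v\in B$ and there are two branches at $v$, neither containing $p$, such that each of them contains a vertex of $N_{M}(v)$ that is a $j$-fork away from $v$. This property depends only on the part of $B$ outside the branch at $v$ that contains $p$. Its probability $z_{j}$ does not depend on $p$ and $v$, and the events decrease with $j$. By induction, a vertex of $B_{j}$ is a $j$-fork away from every other vertex, so $P(o\in B_{j})\leq z_{j}$.

We first show that $z_{j}\rightarrow0$. Suppose not. Let $A$ be the set of vertices $v$ for which there is a $p$ such that $v$ is a $j$-fork away from $p$ for all $j$. Then $P(o\in A)>0$. As balls are finite, each $v\in A$ has two vertices in $N_{M}(v)$, lying in different branches at $v$, that are $j$-forks away from $v$ for all $j$. Call these the successors of $v$; they lie in $A$.

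Let $Y$ be the union of the paths of length at most $M$ joining two distinct points of $A$. This is a factor of i.i.d. that induces a graph of minimal degree at least $2$, and every successor has degree at least $3$ in it. So each vertex of $Y$ is joined within $Y$ to a vertex of degree at least $3$ by a path of length at most $2M$. Let each vertex of degree $2$ send unit mass to each of the nearest such vertices. No vertex receives more than $2Md$. Hence the vertices of degree at least $3$ have density at least $\sigma/(2Md+1)$, where $\sigma=P(o\in Y)>0$. Also,
\[
\sigma\leq d^{M+1}P(o\in B)<e^{-38d^{2}(D+1)}\text{.}
\]
But Lemma \ref{thin} gives $\log(1/\sigma)\leq5d(2Md+1)\leq35d^{2}(D+1)$, a contradiction.

Now let $R$ be the radius of the rule and let $m=R+1$. If $v$ is a $(j+m)$-fork, then there are vertices $u,u^{\prime}$ in different branches at $v$, at distance between $m$ and $mM$ from $v$, that are both $j$-forks away from $v$. For fixed $u,u^{\prime}$ these two events depend on the restrictions of $B$ to two subtrees at distance at least $2m>2R$, so they are independent. Thus
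\[
z_{j+m}\leq Kz_{j}^{2}\text{, where }K=d^{2(mM+1)}\text{.}
\]
Choose $j_{0}$ with $Kz_{j_{0}}\leq1/2$. Then $Kz_{j_{0}+im}\leq2^{-2^{i}}$ for all $i\geq0$, and the required bound follows. $\square$

\section{From approximate to exact colourings \label{exact}}

By a \emph{partial }$k$\emph{-colouring} we mean a map $c$ from a subset of $V$ to $\{1,\ldots,k\}$, not necessarily proper. A vertex $u$ is $D$\emph{-free} for $c$ if

\begin{itemize}
\item $c$ is defined and proper on $N_{D+1}(u)$, and
\item there is a proper $k$-colouring $c^{\prime}$ of $N_{D+1}(u)$ that agrees with $c$ outside $N_{D}(u)$ and satisfies $c^{\prime}(u)\neq c(u)$.
\end{itemize}

\noindent We call $c^{\prime}$ an \emph{alternative} for $u$. This is a quantitative form of not being frozen, a notion from the study of random graph colourings \cite{molloy}. The goal of this section is the following criterion.

\begin{theorem}
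\label{criterion}Let $d,k\geq3$ and $D\geq0$. Assume that there is a factor of i.i.d. partial $k$-colouring of $T_{d}$ such that
\begin{equation}
P(o\text{ is not }D\text{-free})<e^{-40d^{2}(D+1)}\text{.}\tag{2}
\end{equation}
Then $\chi_{\mu}(G)\leq k$ for every acyclic Borel graph $G$ with degrees at most $d$ and every Borel probability measure $\mu$. Moreover, $T_{d}$ has a finitary factor of i.i.d. proper $k$-colouring with the tail bound of Theorem \ref{finitary}.
\end{theorem}

The overall plan, a random phase followed by a deterministic treatment of what remains, is familiar from distributed algorithms for colouring trees; see Y.-J. Chang, T. Kopelowitz and S. Pettie \cite{ckp}. Here we do not need the remaining components to be small, or even finite. The deterministic step is as follows.

\begin{lemma}
\label{insert}Let $k\geq3$ and $M=2D+3$. Let $c$ be a partial $k$-colouring of $T$, let $B$ be the set of vertices that are not $D$-free, and let $(B_{j})$ be the $M$-peeling of $B$. Let $g:V\rightarrow\{1,\ldots,Q\}$ be injective on every ball of radius $M$. Then one can define proper $k$-colourings $c_{j}$ of $V\setminus B_{j}$ $(j\geq0)$, equivariantly in $(c,g)$, such that for a constant $C=C(D,Q)$ the following hold.\newline a) $c_{j}(v)$ is determined by the restrictions of $c$ and $g$ to $N_{C(j+1)}(v)$.\newline b) If $B_{j}\cap N_{C(j+1)}(v)=\emptyset$, then $c_{j^{\prime}}(v)=c_{j}(v)$ for all $j^{\prime}\geq j$.
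\end{lemma}

\noindent\textbf{Proof.} Start with the restriction of $c$ to $V\setminus B$, which is proper. We insert the vertices of $B\setminus B_{j}$ in $jQ$ rounds. For $i=j-1,j-2,\ldots,0$ in this order, and for $q=1,\ldots,Q$, the round $(i,q)$ inserts all $v\in B_{i}\setminus B_{i+1}$ with $g(v)=q$.

Let $v$ be such a vertex. Call a branch at $v$ \emph{busy} if it meets $B_{i}\cap N_{M}(v)$. At most two branches are busy. Since $k\geq3$, there is a colour not currently carried by a neighbour of $v$ in a busy branch. Let $\ell$ be the least one.

Consider a neighbour $u$ of $v$ that currently has colour $\ell$. Its branch is not busy, and all previously inserted vertices lie in $B_{i}$, so $u\notin B$. Let $c^{\prime}$ be the lexicographically first alternative for $u$, where the vertices are ordered by $g$. Let $Z$ be the component of $u$ in the set of currently coloured vertices of $N_{D}(u)$, and recolour $Z$ according to $c^{\prime}$. After doing this for all such $u$, give $v$ the colour $\ell$.

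Note that each vertex recoloured here lies in $N_{D+1}(v)$ and is joined to $v$ by a path whose vertices, apart from $v$, were already coloured. Vertices inserted in the same round are more than $2M$ apart, so their insertions do not interact.

We check that the colouring stays proper. Let $u$, $c^{\prime}$ and $Z$ be as above and let $S$ be the branch at $v$ containing $u$. Then $Z\subseteq S$, because $v$ was uncoloured. We claim that just before the insertion, every coloured vertex $x\in S\cap N_{D+1}(u)$ has colour $c(x)$. Since $S$ is not busy, $x$ is not a previously inserted vertex. Suppose that $x$ was recoloured during the insertion of an earlier vertex $v^{\prime}\in B_{i}$. The path from $v^{\prime}$ to $x$ avoids the uncoloured vertex $v$, so $v^{\prime}\in S$. The distance from $v^{\prime}$ to $v$ is at most $(D+1)+(D+2)=M$. This makes $S$ busy, and the claim follows.

The edges inside $Z$ are properly coloured by $c^{\prime}$. If $x\notin Z$ is a previously coloured vertex adjacent to $Z$, then $x\in S$ and $x$ has distance $D+1$ from $u$. So $x$ has colour $c(x)=c^{\prime}(x)$, and the edge from $x$ to $Z$ is properly coloured. Finally, $c^{\prime}(u)\neq c(u)=\ell$. Hence the new colouring is proper. Let $c_{j}$ be the result of the last round.

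The effect of a round on a vertex $x$ depends only on the current colouring of $N_{M}(x)$ and on $c$, $g$ and $B_{i}$ within distance $2M$ of $x$. Whether a vertex lies in $B_{i}$ depends on $c$ within distance $(i+1)M$. This gives a). The construction of $c_{j^{\prime}}$ consists of some rounds that only affect vertices within distance $D+1$ of $B_{j}$, followed by the same $jQ$ rounds as for $c_{j}$. In each of these a discrepancy spreads by at most $M$. This gives b). $\square$\bigskip

We shall use the measurable Local Lemma of A. Bernshteyn \cite[Theorem 2.20]{bern2}. Let $X$ be a standard Borel space and $\Lambda$ a finite set. A \emph{constraint} consists of a finite set $F\subseteq X$ and a set of forbidden maps $F\rightarrow\Lambda$. Consider a Borel family of constraints in which the sets $F$ have bounded size and each of them meets the sets of at most $n$ other constraints. Suppose that a uniformly random map violates each constraint with probability at most $p$, where
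\begin{equation}
p(n+1)^{8}\leq2^{-15}\text{.}\tag{3}
\end{equation}
The theorem states that for every Borel probability measure $\mu$ on $X$ there is then a $\mu$-measurable map $X\rightarrow\Lambda$ violating none of the constraints. \bigskip

\noindent\textbf{Proof of Theorem \ref{criterion}.} The inequality (2) is strict and concerns a fixed ball, so we may assume that the partial colouring is given by a local rule, of radius $R$ and with input set $\Lambda$. Let $B$ be the set of vertices that are not $D$-free. It is given by a local rule as well, and Lemma \ref{peel} applies to it.

Let $G$ and $\mu$ be given. By attaching infinite trees to the vertices of degree less than $d$, we may assume that $G$ is $d$-regular, so that its components are copies of $T$. After replacing $\mu$ by a measure with fewer null sets, we may also assume that the union of the components meeting a null set is null.

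For a labelling $\omega:X\rightarrow\Lambda$, apply the local rule on each component to get $c$, $B$ and $(B_{j})$. Fix $j$, and impose for each $x\in X$ the constraint $x\notin B_{j}$. It involves the labels within distance $r=R+(j+1)M$ of $x$. So we can take $n=d^{2r+1}$, which is exponential in $j$, while Lemma \ref{peel} allows us to take $p=\exp(-e^{\beta j})$. For large $j$ the condition (3) holds, and we get a $\mu$-measurable $\omega$ for which $B_{j}$ is empty.

By \cite{kst} there is a finite valued Borel map $g$ on $X$ that is injective on balls of radius $M$. Lemma \ref{insert}, applied on each component, gives a proper $k$-colouring $c_{j}$ of all of $X$. The map $\omega$ is Borel on a conull Borel union of components, and by a) so is $c_{j}$. Hence $\chi_{\mu}(G)\leq k$.

We turn to the finitary statement. By A. Holroyd, O. Schramm and D. Wilson \cite{hsw}, a graph of bounded degree has a finitary factor of i.i.d. proper colouring with finitely many colours, whose coding radius exceeds $r$ with probability at most the reciprocal of a tower of height proportional to $r$. Apply this to the graph that joins vertices of $T$ at distance at most $2M$ to get $g$, and let $c$ be given by the local rule with independent input.

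The hypothesis of b) fails at $o$ with probability at most $d^{C(j+1)+1}\exp(-e^{\beta j})$, which tends to $0$. So almost surely the sequence $c_{j}(v)$ is eventually defined and constant for every $v$, and the limit is a proper $k$-colouring of $T$. The hypothesis of b) at $o$, and the value $c_{j}(o)$, can be read off from $c$ and $g$ on a ball of radius $O(j)$. Therefore the coding radius is $O(j)$, unless this hypothesis fails or some vertex of the ball has coding radius greater than $j$ for $g$. Both events have probability at most $\exp(-e^{\beta j/2})$ for large $j$. $\square$

\section{One extra colour \label{extra}}

The first inequality in Theorem \ref{plusone} will be immediate from the criterion. For the second we move monochromatic edges along paths, much as augmenting paths are used for matchings in \cite{ln}.

\begin{lemma}
\label{approx}If $d\leq2k-2$, then $\chi_{d}^{\mathrm{ap}}\leq k$.
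\end{lemma}

\noindent\textbf{Proof.} Choose a sequence of factor of i.i.d. maps $V\rightarrow\{1,\ldots,k\}$ for which the probability that an edge is monochromatic tends to its infimum. Let $c$ be a subsequential limit in distribution. It suffices to show that $c$ is almost surely proper.

Almost surely, no change at finitely many vertices removes more monochromatic edges from $c$ than it creates. Otherwise, for some $r$, such an improvement is possible within $N_{r}(o)$ with positive probability. Take new i.i.d. labels. Let every vertex $v$ whose label is the largest in $N_{2r+2}(v)$ make an improvement within $N_{r}(v)$ if there is one, using the labels to choose it. These improvements affect disjoint sets of edges. Applied to the late members of our sequence, this operation lowers the probability of a monochromatic edge by a fixed positive amount, which is impossible.

Let $(v_{0},v_{1})$ be an oriented monochromatic edge. We extend it to a ray $v_{0},v_{1},v_{2},\ldots$ with the following property. For each $i\geq1$, giving $v_{t}$ the colour $c(v_{t+1})$ for all $1\leq t<i$ creates as many monochromatic edges as it removes, and leaves $v_{i-1}v_{i}$ monochromatic. Call this operation the \emph{shift to} $v_{i}$.

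Suppose that $v_{i}$ has been defined, and perform the shift to $v_{i}$. Apart from $v_{i-1}$, the vertex $v_{i}$ has at most $2k-3$ neighbours. So one of the $k-1$ colours different from $c(v_{i})$ occurs on them at most once. Giving this colour to $v_{i}$ removes at least one monochromatic edge and creates at most one. As it cannot be an improvement, it removes exactly one and creates exactly one, say $v_{i}v_{i+1}$. This continues the ray, and $c(v_{i+1})\neq c(v_{i})$. To be equivariant, we always choose the least possible colour.

We claim that the rays $(v_{i})_{i\geq1}$ and $(u_{j})_{j\geq1}$ coming from two different oriented monochromatic edges are disjoint. Suppose that $v_{i}=u_{j}$, with $i,j\geq1$ and $i+j$ minimal. If $v_{i-1}=u_{j-1}$, then minimality forces $i=1$ or $j=1$. The edge $v_{i-1}v_{i}$ is then monochromatic in $c$, so $i=j=1$ and the two oriented edges coincide. Thus $v_{i-1}\neq u_{j-1}$, and the shifts to $v_{i}$ and to $u_{j}$ take place in different branches at $v_{i}$. After both shifts, $v_{i}$ lies on at least two monochromatic edges, while some other colour occurs at most once on its neighbours. Recolouring $v_{i}$ then gives an improvement, and the claim follows.

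Now let $v_{1}$ send unit mass to each $v_{i}$ with $i\geq1$. Every vertex receives at most $1$, while an endpoint of a monochromatic edge sends infinite mass. So almost surely there are no monochromatic edges. $\square$\bigskip

\noindent\textbf{Proof of Theorem \ref{plusone}.} Let $k=\chi_{d}^{\mathrm{ap}}+1\geq3$. Take a factor of i.i.d. with values in $\{1,\ldots,k-1\}$ in which an edge is monochromatic with probability less than $e^{-40d^{2}}/d$, and regard it as a $k$-colouring. A vertex that lies on no monochromatic edge is $0$-free, because it can switch to the colour $k$. So (2) holds with $D=0$, and Theorem \ref{criterion} gives $\chi_{\mu}(G)\leq k$. Lemma \ref{approx} gives $\chi_{d}^{\mathrm{ap}}\leq\lceil d/2\rceil+1$. $\square$

\section{Three colours in degree four \label{greedy}}

From now on $d=4$ and $k=3$. There is no spare colour, so we need an approximate colouring that is flexible in itself. We use a version of the greedy algorithms that D. Achlioptas and C. Moore \cite{am} and L. Shi and N. Wormald \cite{sw} analysed on random graphs; Thornton \cite{thornton} runs such an algorithm on the tree. Our version is timed so that the decisive differential equation is linear and can be solved by hand. The additional property that we need is Lemma \ref{blocked}.

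The algorithm has $N$ steps and starts with all vertices uncoloured. In step $n$, each uncoloured vertex looks at the colours that its neighbours received in earlier steps.

\begin{itemize}
\item If it sees at least two different colours, then it is \emph{forced}. It takes the remaining colour, or a uniformly random colour if none remains.
\item Otherwise, if it is eligible, then it is \emph{chosen} with probability $p_{n}$. A chosen vertex takes a uniformly random colour among those it does not see.
\end{itemize}

\noindent Each step has one of two types. In a step of type I all vertices are eligible. In a step of type II the eligible vertices are those with exactly one coloured neighbour. All random choices are independent, so the outcome is a factor of i.i.d. partial $3$-colouring. Its distribution is invariant under permuting the colours.

Let $p,u$ be adjacent and let $T(u)$ be the branch at $p$ containing $u$. We root it at $u$, so each of its vertices has three children. The \emph{isolated run} on $T(u)$ is the algorithm run with $p$ kept uncoloured. Let $\tau_{u}$ be the step in which $u$ is coloured in the isolated run, with $\tau_{u}=\infty$ if there is none, and let $\kappa_{u}$ be its colour. Given any finite value of $\tau_{u}$, the colour $\kappa_{u}$ is uniform. The following is clear from the rules. \medskip

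\noindent($\ast$) \emph{Suppose that $p$ is coloured in step $n$. Then the evolution on $T(u)$ is determined by $n$, the colour of $p$ and the random choices in $T(u)$. It agrees with the isolated run up to and including step $n$. If $\tau_{u}\leq n$, then it agrees with the isolated run throughout.} \medskip

The algorithm will be governed by the following two systems, where $y=1-(4a+2b)/3$:
\begin{align}
w^{\prime} & =-2w-yw, & a^{\prime} & =3w-a-ya, & b^{\prime} & =\tfrac{2}{3}a-yb;\tag{I}\\
w^{\prime} & =-2w, & a^{\prime} & =3w-a-y, & b^{\prime} & =\tfrac{2}{3}a.\tag{II}
\end{align}

\begin{lemma}
\label{ode}There exist $0<s_{0}<s_{1}$ and $0<\gamma\leq1/2$ with the following property. Start from $(w,a,b)=(1,0,0)$ and follow (I) on $[0,s_{0}]$, (II) on $[s_{0},s_{1}]$ and (I) on $[s_{1},\infty)$. Then the solution exists for all time, $y\geq2\gamma$ throughout, and $a>0$ on $[s_{0},s_{1}]$.
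\end{lemma}

\noindent\textbf{Proof.} First follow (II) from time $0$. Then $w=e^{-2s}$ and
\[
a^{\prime}=\tfrac{1}{3}a+\tfrac{2}{3}b+3e^{-2s}-1\text{,}\qquad b^{\prime}=\tfrac{2}{3}a\text{.}
\]
The eigenvalues are $r_{\pm}=(1\pm\sqrt{17})/6$, and a particular solution is $a=-\frac{27}{19}e^{-2s}$, $b=\frac{3}{2}+\frac{9}{19}e^{-2s}$. Using $y(0)=1$ and $y^{\prime}(0)=-8/3$ we get
\begin{align*}
y(s) & =\frac{30}{19}e^{-2s}+\frac{67/\sqrt{17}-11}{38}e^{r_{+}s}-\frac{67/\sqrt{17}+11}{38}e^{r_{-}s}\\
& \geq1.5e^{-2s}+0.13e^{0.85s}-0.72e^{-0.5s}\text{.}
\end{align*}
This is positive for all $s\geq0$. Indeed, for $s\geq2$ the second term exceeds the third in absolute value. For $s\leq2$ the sum of the first two terms is at least
\[
2\sqrt{0.195}\,e^{-0.575s}\geq2\sqrt{0.195}\,e^{-0.15}e^{-0.5s}>0.75e^{-0.5s}\text{.}
\]
Since $y(0)=w(0)$ and $y\rightarrow\infty$, there is a first time $s_{1}$ at which $y=\frac{5}{2}w$.

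Now use (I) instead on a short initial interval $[0,s_{0}]$. If $s_{0}$ is small enough, then $a(s_{0})>0$, and by continuous dependence we have $0<y<3w$ on $[0,s_{1}]$ and $y(s_{1})>2w(s_{1})$. On $[s_{0},s_{1}]$ this gives $a^{\prime}>-a$, so $a>0$ there.

Put $U=3w+2a+b=3w+\frac{3}{2}(1-y)$. Then $U(s_{1})<3/2$. Under (I) the functions $w,a,b$ stay nonnegative, so $y\geq1-\frac{2}{3}U$, and
\[
U^{\prime}=-yU-\tfrac{4}{3}a\text{.}
\]
Hence $U$ does not increase after $s_{1}$. The solution is therefore bounded, and $y\geq1-\frac{2}{3}U(s_{1})>0$ on $[s_{1},\infty)$. $\square$

\begin{lemma}
\label{schedule}For every $\delta>0$ one can choose $0<h<\delta$, the number $N$, the probabilities $p_{n}$ and the types of the steps so that the following hold.\newline a) $P(\tau_{u}=n\mid\tau_{u}\geq n)=h$ for $1\leq n\leq N$.\newline b) In the isolated run, $P(u\text{ is chosen}\mid\tau_{u}=n)\geq\gamma$ for $1\leq n\leq N$.\newline c) On $T$, a vertex stays uncoloured with probability less than $\delta$, and an edge is monochromatic with probability at most $13h$.
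\end{lemma}

\noindent\textbf{Proof.} Fix $S>s_{1}$ with $e^{-\gamma(S-s_{1})}<\delta/2$. Let $h$ be small and let $N=\lfloor S/h\rfloor$. Let step $n$ have type II if $s_{0}<nh\leq s_{1}$, and type I otherwise.

Consider the isolated run after step $n$, conditioned on $\tau_{u}>n$. We follow the probabilities of four events:
\begin{align*}
w_{n} & :\text{ no child of }u\text{ is coloured;}\\
a_{n} & :\text{ exactly one child is coloured;}\\
b_{n} & :\text{ exactly two children are coloured, and their colours agree;}\\
f_{n} & :\text{ the children show at least two colours.}
\end{align*}
Initially $(w_{0},a_{0},b_{0},f_{0})=(1,0,0,0)$. Define $p_{n+1}$ recursively by
\[
p_{n+1}(1-f_{n})=h-f_{n}\text{ \ (type I),}\qquad p_{n+1}a_{n}=h-f_{n}\text{ \ (type II).}
\]
As long as these numbers lie in $[0,1]$, this choice gives a).

By ($\ast$), the children of $u$ follow independent isolated runs until $u$ is coloured. So, given what $u$ has seen so far, each uncoloured child is coloured in the next step with probability $h$ and gets a uniform colour. This happens independently for different children and independently of the choice made at $u$.

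Put $y_{n}=1-(4a_{n}+2b_{n})/3$. Suppose that so far the $p_{n}$ have been nonnegative and $O(h)$. Then $w_{n},a_{n},b_{n}$ change by $O(h)$ per step. A new colour differs from an earlier one with probability $2/3$, so
\[
f_{n+1}=h\left(\tfrac{4}{3}a_{n}+\tfrac{2}{3}b_{n}\right)+O(h^{2})\text{,}\qquad h-f_{n}=hy_{n}+O(h^{2})\text{.}
\]
Conditioning on $\tau_{u}>n+1$ divides probabilities by $1-h$. For a step of type II we obtain, up to errors $O(h^{2})$,
\[
w_{n+1}-w_{n}=-2hw_{n}\text{,}\quad a_{n+1}-a_{n}=h(3w_{n}-a_{n}-y_{n})\text{,}\quad b_{n+1}-b_{n}=\tfrac{2}{3}ha_{n}\text{.}
\]
For a step of type I the term $-hy_{n}$ is absent, and instead all three quantities are multiplied by $1-p_{n+1}=1-hy_{n}+O(h^{2})$. These are the Euler schemes for (II) and (I).

Near the solution of Lemma \ref{ode} on $[0,S]$, the quantity $y_{n}$ is bounded away from $0$, and so is $a_{n}$ in the steps of type II. There $p_{n+1}$ is indeed positive and $O(h)$. By induction and the discrete Gronwall inequality, for small $h$ the sequence $(w_{n},a_{n},b_{n})$ stays within $O(h)$ of that solution for all $n\leq N$. The probability in b) equals $(h-f_{n-1})/h=y_{n-1}+O(h)$, which is at least $\gamma$.

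For $nh>s_{1}$ we have $p_{n}\geq\gamma h$ and all vertices are eligible. By the choice of $S$, a vertex stays uncoloured with probability less than $\delta$ when $h$ is small. By a), two independent copies of $\tau_{u}$ take the same finite value with probability at most $h$. An edge can be monochromatic only if its endpoints are coloured in the same step, or one of them sees all three colours when it is coloured. By ($\ast$), the first event has probability at most $h$. An uncoloured vertex comes to see three colours only if two of its four neighbours are coloured in the same step before it, and this has probability at most $6h$. This proves c). $\square$\bigskip

Consider the final partial colouring on $T(u)$. A vertex is $0$\emph{-blocked} if it is coloured. It is $(j+1)$\emph{-blocked} if it is coloured and, for each of the two colours different from its own, it has a $j$-blocked child of that colour. We study this under two kinds of distributions on $T(u)$, where $1\leq n\leq N$ and $\ell$ is a colour:

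\begin{itemize}
\item the \emph{early} distribution: the isolated run, conditioned on $\tau_{u}=n$ and $\kappa_{u}=\ell$;
\item the \emph{late} distribution: the run in which $p$ gets the colour $\ell$ in step $n$, conditioned on $\tau_{u}>n$.
\end{itemize}

\noindent Let $x_{j}$ be the maximum, over all these distributions, of the probability that $u$ is $j$-blocked.

\begin{lemma}
\label{blocked}There is an absolute constant $j_{0}$ such that for every algorithm given by Lemma \ref{schedule} with $\delta\leq1/50$ we have
\[
x_{j}\leq2^{-2^{j-j_{0}}}\text{ \ (}j\geq j_{0}\text{).}
\]\end{lemma}

\noindent\textbf{Proof.} Fix one of the distributions. If $u$ is never coloured, then it is not blocked. Otherwise, let $t$ be the step in which it is coloured. Call a child $z$ early if $\tau_{z}\leq t$, and late otherwise. Reveal $t$, the random choices at $u$, the set of early children and the pairs $(\tau_{z},\kappa_{z})$ of the early children.

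These data determine the colour of $u$ and the event on which we conditioned. Each possible outcome is an intersection of events that concern $u$ and the three subtrees $T(z)$ separately. So by ($\ast$) the three subtrees are conditionally independent. An early child has an early distribution and a late child has a late one. A $(j+1)$-blocked vertex needs two $j$-blocked children, so
\begin{equation}
x_{j+1}\leq3x_{j}^{2}\text{.}\tag{4}
\end{equation}
To make use of (4), we have to show that $x_{j}$ becomes small after a bounded number of steps.

Write $x=x_{j}$, and call the two colours different from that of $u$ \emph{needed}. The distribution of a late child is invariant under exchanging the needed colours. So for each needed colour, a late child is $j$-blocked and has that colour with probability $\theta/2$, for some $\theta\leq x$. We bound the conditional probability $\pi$ that $u$ is $(j+1)$-blocked in three cases.

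If all three children are late, then
\[
\pi=1-2(1-\theta/2)^{3}+(1-\theta)^{3}=\tfrac{3}{4}\theta(2\theta-\theta^{2})\leq\tfrac{3}{4}x\leq x-x^{2}/4\text{.}
\]
If at most two children are late and some needed colour occurs on no early child, then
\[
\pi\leq1-(1-x/2)^{2}=x-x^{2}/4\text{.}
\]
In the remaining case, two early children carry the two needed colours. Condition on the subtree of the third child. Then one of the two is the only child with its colour, and it has to be $j$-blocked. So $\pi\leq x$.

Call $u$ \emph{good} if it is never coloured or its early children show at most one colour. For good $u$ the last case does not occur. We claim that $u$ is good with probability at least $\gamma/2$.

Under an early distribution, $u$ is chosen with probability at least $\gamma$, by Lemma \ref{schedule} and colour symmetry. The children coloured before step $n$ then show at most one colour, and with conditional probability at least $1-3h$ no child is coloured in step $n$. So $u$ is good with probability at least $\gamma(1-3h)\geq\gamma/2$.

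Consider a late distribution. If $n=N$, then $u$ is never coloured, so assume $n<N$. Let $m\geq n$ be the first step after which $u$ or one of its children has a colour. If there is no such step, or no child has a colour after step $m$, then $u$ is good. The probability that the children show two colours after step $n$ is $f_{n}\leq h$. Given any value $m>n$, the probability that two children are coloured in step $m$ is at most $3h^{2}/h=3h$. If the children show exactly one colour after step $m$, then this colour is uniform, so it differs from $\ell$ with probability $2/3$. In that case $u$ is coloured by step $m+1$, unless the algorithm has ended. The probability that a further child is coloured in step $m+1$, while $u$ is still uncoloured after step $m$, is at most $3h$. Hence $u$ is good with probability at least $2/3-7h\geq1/2$, and the claim follows.

Averaging the bounds on $\pi$, we get
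\[
x_{j+1}\leq x_{j}-\frac{\gamma}{8}x_{j}^{2}\text{.}
\]
So $x_{j_{0}}\leq1/6$ for some $j_{0}$ depending only on $\gamma$. By (4) we then have $3x_{j}\leq2^{-2^{j-j_{0}}}$ for all $j\geq j_{0}$. $\square$\bigskip

\noindent\textbf{Proof of Theorem \ref{four}.} Root $T$ at $o$ and let $D\geq1$. Suppose that the outcome of the algorithm is defined and proper on $N_{D+1}(o)$ and that no neighbour of $o$ is $D$-blocked. We claim that $o$ is $D$-free.

Let $j\geq1$, and let $z\neq o$ be a vertex at distance at most $D+1-j$ from $o$ that is not $j$-blocked. We show by induction on $j$ that the colour of $z$ can be changed by a recolouring of $T(z)\cap N_{j-1}(z)$ that keeps the colouring proper on $T(z)\cap N_{D+1}(o)$. There is a colour $\ell$, different from that of $z$, such that no child of colour $\ell$ is $(j-1)$-blocked. For $j=1$ this means that there are no children of colour $\ell$. For $j>1$ we can change their colours by induction, in disjoint subtrees. Then we give $z$ the colour $\ell$. Now give $o$ any new colour, and apply the case $j=D$ to those neighbours of $o$ that have this colour. This produces an alternative for $o$, as claimed.

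Reveal the data at $o$ as in the proof of Lemma \ref{blocked}. If $o$ is coloured, then each of its four branches has an early or a late distribution. Together with Lemma \ref{schedule} c), this gives
\[
P(o\text{ is not }D\text{-free})\leq4\cdot2^{-2^{D-j_{0}}}+14\cdot4^{D+2}\delta
\]
for $D\geq j_{0}$ and $\delta\leq1/50$. The constant $j_{0}$ does not depend on $\delta$. So we can first choose $D$ large and then $\delta$ small to make the right hand side less than $e^{-640(D+1)}$. This is the condition (2) for $d=4$ and $k=3$, and Theorem \ref{criterion} finishes the proof. $\square$\bigskip

\noindent\textbf{Proof of Theorem \ref{finitary}.} In the proofs of Theorem \ref{four} and Theorem \ref{plusone} we verified (2) for the two choices of $d$ and $k$. The result is now the second assertion of Theorem \ref{criterion}. $\square$

\begin{thebibliography}{99}

\bibitem{am} D. Achlioptas and C. Moore, Almost all graphs with average degree 4 are 3-colorable, J. Comput. System Sci. 67 (2003).

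\bibitem{bsz} \'{A}. Backhausz and B. Szegedy, On large-girth regular graphs and random processes on trees, Random Structures Algorithms 53 (2018).

\bibitem{bern1} A. Bernshteyn, Measurable versions of the Lov\'{a}sz Local Lemma, Adv. Math. 353 (2019).

\bibitem{bern2} A. Bernshteyn, Distributed algorithms, the Lov\'{a}sz Local Lemma, and descriptive combinatorics, Invent. Math. 233 (2023).

\bibitem{bowen} L. Bowen, The ergodic theory of free group actions: entropy and the $f$-invariant, Groups Geom. Dyn. 4 (2010).

\bibitem{ckp} Y.-J. Chang, T. Kopelowitz and S. Pettie, An exponential separation between randomized and deterministic complexity in the LOCAL model, SIAM J. Comput. 48 (2019).

\bibitem{cmt} C. Conley, A. Marks and R. Tucker-Drob, Brooks' theorem for measurable colorings, Forum Math. Sigma 4 (2016).

\bibitem{hls} H. Hatami, L. Lov\'{a}sz and B. Szegedy, Limits of locally-globally convergent graph sequences, Geom. Funct. Anal. 24 (2014).

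\bibitem{hsw} A. Holroyd, O. Schramm and D. Wilson, Finitary coloring, Ann. Probab. 45 (2017).

\bibitem{kst} A. Kechris, S. Solecki and S. Todorcevic, Borel chromatic numbers, Adv. Math. 141 (1999).

\bibitem{kun} G. Kun, The measurable Hall theorem fails for treeings, arXiv:2106.02013.

\bibitem{ln} R. Lyons and F. Nazarov, Perfect matchings as IID factors on non-amenable groups, European J. Combin. 32 (2011).

\bibitem{lp} R. Lyons and Y. Peres, Probability on Trees and Networks, Cambridge University Press, 2016.

\bibitem{marks} A. Marks, A determinacy approach to Borel combinatorics, J. Amer. Math. Soc. 29 (2016).

\bibitem{molloy} M. Molloy, The freezing threshold for $k$-colourings of a random graph, J. ACM 65 (2018).

\bibitem{rahman} M. Rahman, Factor of IID percolation on trees, SIAM J. Discrete Math. 30 (2016).

\bibitem{sw} L. Shi and N. Wormald, Colouring random 4-regular graphs, Combin. Probab. Comput. 16 (2007).

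\bibitem{thornton} R. Thornton, Factor of iid colorings of trees, arXiv:2402.02575.

\end{thebibliography}

\end{document}
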